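\documentclass{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\QK}{QK}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cT}{{\mathcal T}}
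\newcommand{\fb}{{\mathfrak b}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\sg}[1]{\langle #1\rangle}
\newcommand{\pat}[1]{\texttt{#1}}

\begin{document}

\title[A Littlewood-Richardson rule for quantum $K$-theory]
{A Littlewood-Richardson rule for minuscule classes in the equivariant
quantum $K$-theory of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a type-uniform and cancellation-free formula for the product of any two minuscule Schubert classes in the equivariant quantum $K$-theory ring of any flag variety of simply laced type. In type A the formula multiplies two arbitrary Grassmannian classes on any partial or complete flag variety. For a minuscule variety it gives the entire multiplication table.
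\end{abstract}

\maketitle

\section{Introduction}

Let $Y=G/Q$ be a flag variety of a simple complex group $G$. The equivariant quantum $K$-theory ring $\QK_T(Y)$ \cite{Gi} has a basis of Schubert classes, and one would like to express its structure constants by a formula without cancellation. We call a Schubert class of $Y$ {\em minuscule\/} if it is pulled back from a minuscule quotient $G/P$ of $Y$. In type A these are the classes of Grassmannian permutations. In this paper we assume that $G$ has type A, D, or E, and give such a formula for every product of two minuscule classes on every flag variety of $G$.

Buch, Chaput, Mihalcea, and Perrin \cite{BCMP18} found a type-uniform formula for multiplication with the divisor class of a cominuscule variety. Chevalley formulas have since been obtained for $G/B$ \cite{LNS} and for further partial flag varieties \cite{KLNS}. Other positive formulas allow one factor to be a special Schubert class \cite{BM, BCP, FGLX, NNS} or a hook \cite{Ha}. The positivity conjecture stated in \cite{BCMP18} has recently been proved for all flag varieties \cite{BCMP26}, following the non-equivariant minuscule case \cite{BCMP22}. These proofs use vanishing theorems and do not produce a rule. Littlewood-Richardson rules have been published for several specializations of the ring, including the cohomology and $K$-theory of minuscule varieties \cite{TY, BS}, the equivariant $K$-theory of Grassmannians and two-step flag varieties \cite{PY, KZ}, and the equivariant quantum cohomology of Grassmannians \cite{Bu}. The lack of a rule for the quantum $K$-theory of Grassmannians is pointed out in \cite{GKM, Ha}.

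Our main result writes each structure constant in a product of two minuscule classes, up to the predicted sign, as a sum over the leaves of an explicit finite forest. Each leaf contributes a product of factors $e^{-\be}$ and $e^{-\be}-1$, where $\be$ is a positive root. The two classes may come from different minuscule quotients. When $Y$ is itself minuscule, all of its Schubert classes are minuscule. The divisor in the Chevalley formula of \cite{BCMP18} is then replaced with an arbitrary Schubert class, simultaneously for Grassmannians, maximal orthogonal Grassmannians, even quadrics, the Cayley plane, and the Freudenthal variety. When $Y=G/B$, the rule also computes the Pontryagin product of two minuscule classes in the equivariant $K$-homology of the affine Grassmannian.

The proof takes place on a product $X\times X'$ of two minuscule varieties. A Borel subgroup has finitely many orbits on this product \cite{Li, AP}. We describe orbits by sets of orthogonal roots and study them with minimal parabolic subgroups, as in the work of Richardson and Springer \cite{RS} and of Gandini and Maffei \cite{GM} on symmetric varieties. Such orbits have been applied to classical Schubert calculus by Wyser \cite{Wy}. We degenerate orbit closures one root subgroup at a time, an idea that goes back to Hirschowitz \cite{Hi} and underlies the rules of Vakil \cite{Va} and Knutson \cite{Kn}. To control signs in $K$-theory we attach a fractional boundary divisor to each orbit and move it across walls. The resulting classes are close relatives of the twisted motivic Chern classes of Koncki and Weber \cite{KW}. The quantum terms are identified using two theorems of Kato \cite{Ka1, Ka2}.

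Our theorem does not cover Lagrangian Grassmannians or odd quadrics, which are included in \cite{BCMP18}. For these spaces a minimal parabolic subgroup can give a double cover of an orbit closure, so Lemma~\ref{lem:parab}(a) fails.

Section~\ref{sec:qk} collects the facts we need about quantum $K$-theory. The rule is stated in Theorem~\ref{thm:main} in Section~\ref{sec:rule}, and is followed by two examples. Section~\ref{sec:geom} gives a geometric proof of each step of the rule. Section~\ref{sec:init} identifies its starting point and completes the proof.

\section{Quantum $K$-theory of flag varieties}\label{sec:qk}

\subsection{Equivariant $K$-theory}

Let $G$ be a simple, simply connected complex group of type A, D, or E. Fix a maximal torus and opposite Borel subgroups with $T=B\cap B^-$. Let $\Phi\supset\Phi^+\supset\Delta$ be the roots, positive roots, and simple roots, and let $W$ be the Weyl group. We normalize the inner product by $(\al,\al)=2$ for $\al\in\Phi$ and identify roots with coroots. Set $\Gamma=K^T(\text{point})$ and write $e^\nu=[\C_\nu]\in\Gamma$.

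For $\al\in\Delta$ let $P_\al\supset B$ be the minimal parabolic subgroup. We write $P_\al/B=\bP^1$ and denote its $B$-fixed point by $0$. If $V$ is a $G$-variety and $m:P_\al\times^B V\to V$ is the action map, then the {\em Demazure operator\/} on $K_T(V)=K_B(V)$ is given by $D_\al[\mathcal F]=m_*[P_\al\times^B\mathcal F]$. Twisting by the ideal sheaf of the fiber over $0$ before pushing forward gives the operator $\ov D_\al=D_\al-1$. Both families satisfy the braid relations and define operators $D_w$ and $\ov D_w$ for $w\in W$. They commute with pullback and proper pushforward along $G$-equivariant maps.

\subsection{Schubert varieties}

Let $Y=G/Q$ with $Q\supset B$. Let $\Phi_Q^+$ be the positive roots of the Levi subgroup of $Q$, let $W_Q$ be its Weyl group, with longest element $w_Q$, and let $W^Q$ be the set of minimal representatives of $W/W_Q$. For $w\in W^Q$ we let $\cO_w$ and $\cO^w$ be the classes of the structure sheaves of $Y_w=\ov{Bw.Q}$ and $Y^w=\ov{B^-w.Q}$. The basis dual to $\{\cO^w\}$ consists of the classes $\cI_w$ of the ideal sheaves $I_{\partial Y_w}\subset\cO_{Y_w}$ of the boundaries \cite{Br}. A Bott-Samelson resolution $\pi:\wh Y_w\to Y_w$ has a simple normal crossings boundary $\partial\wh Y_w$ and satisfies
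\begin{equation}\label{eqn:bs}
R\pi_*\cO_{\wh Y_w}=\cO_{Y_w}\quad\text{and}\quad
R\pi_*\cO(-\partial\wh Y_w)=I_{\partial Y_w}\,,
\end{equation}
see e.g.\ \cite[Lemma~5.1]{BCMP26}. In particular, $\cO_w=D_w\cO_1$ and $\cI_w=\ov D_w\cO_1$.

A fundamental weight $\om$ is {\em minuscule\/} if $|(\om,\al)|\leq1$ for all $\al\in\Phi$. The orbit $W\om$ is then the set of shortest vectors in $\om+\Z\Phi$. Let $X=G/P$ be the corresponding minuscule variety. We label its $T$-fixed point $u.P$ by the weight $a=u\om$, and write $X_a$, $\cI_a$, and $\ell(a)$ accordingly. The difference $\om-a$ is the sum of the simple roots in a reduced word for $u\in W^P$. The ample generator $\cO_X(1)$ has weight $-a$ at the point $a$. Its section $p_a$ of weight $-a$ is $B$-semi-invariant on $X_a$, where it cuts out the reduced boundary \cite[\S4.1]{BCMP18}. It vanishes to order one on each component of $\partial\wh X_a$.

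\subsection{Quantum $K$-theory}

The product of $\QK_T(Y)$ is written as $\cO^u\star\cO^v=\sum N^{w,d}_{u,v}\,q^d\,\cO^w$, where $d\in H_2(Y;\Z)$ runs over the effective degrees. In terms of the equivariant $K$-theoretic Gromov-Witten invariants $I_d$, the constants are defined by
\begin{equation}\label{eqn:N}
N^{w,d}_{u,v}\ =\ I_d(\cO^u,\cO^v,\cI_w)-\sum_{x\in W^Q,\ 0<d'\leq d}
N^{x,d-d'}_{u,v}\,I_{d'}(\cO^x,\cI_w)\,.
\end{equation}
We identify $H_2(G/B;\Z)$ with $\Z\Phi$, and let $\ov\ka$ denote the image of $\ka\in\Z\Phi$ in $H_2(Y;\Z)$.

Consider also the affine Grassmannian of the adjoint group of $G$. Its $T$-fixed points $t^\nu$ are indexed by weights, in such a way that $B$ fixes $t^\nu$ when $\nu$ is dominant. Let $\xi_\nu$ be the class of the closure of the orbit of $t^\nu$ under the Iwahori subgroup that lies over $B^-$. These classes form a $\Gamma$-basis for the equivariant $K$-homology. The Pontryagin product is determined by $[t^\nu]\,[t^{\nu'}]=[t^{\nu+\nu'}]$. For a minuscule weight $\om$ we have $G.t^\om=X$ and $\xi_{u\om}=[\cO_{X^u}]$.

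\begin{thm}[Kato]\label{thm:kato}
{\rm(a)} Products of Schubert classes are polynomial in $q$. They are respected by the $\Gamma$-linear map from $K^T(G/B)[q]$ to $K^T(Y)[q]$ that sends $q^\ka\cO^w$ to $q^{\ov\ka}\cO^{\ov w}$, where $\ov w\in W^Q$ represents $wW_Q$.\smallskip

\noindent{\rm(b)} The assignment $\xi_{w\mu}\mapsto q^{-\mu}\cO^w$, for $\mu$ dominant and $w$ shortest in its coset modulo the stabilizer of $\mu$, is a $\Gamma$-linear map that takes the Pontryagin product to the quantum product of $G/B$.
\end{thm}

Part (a) is proved in \cite{Ka2}. Part (b) was conjectured in \cite{LLMS} and is proved in \cite{Ka1} for $\mu\in\Z\Phi$, see also \cite{CL}. In general $q^{-\mu}$ is a formal monomial. The statement reduces to the case $\mu\in\Z\Phi$ by the standard identity $\xi_{w\mu}\,\xi_{\mu'}=\xi_{w(\mu+\mu')}$ for dominant $\mu'$, which holds because the corresponding convolution map is birational.

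\section{Products of minuscule classes}\label{sec:rule}

From now on we fix two minuscule weights $\om$ and $\om'$, possibly equal, with varieties $X=G/P$ and $X'=G/P'$. We assume that $Q\subset P\cap P'$. We also fix a total order $\prec$ on $\Phi^+$ in which roots of smaller height come first.

\subsection{States}

For $a\in W\om$ and $b\in W\om'$ set
\[
\Phi(a,b)=\{\be\in\Phi^+\mid(a,\be)=(b,\be)=-1\}\,.
\]
The sum of two roots from this set is not a root, so distinct elements have inner product $0$ or $1$.

\begin{defn}
A {\em pattern\/} is a triple $(a,b,S)$, where $S\subset\Phi(a,b)$ is a set of pairwise orthogonal roots called {\em arcs}. A {\em gap\/} is a root $\de\in\Phi(a,b)\ssm S$ that is orthogonal to every arc $\be\prec\de$. The {\em dimension\/} of the pattern is $\ell(a)+\ell(b)$ minus the number of gaps. A {\em state\/} $\si$ is a pattern together with a rational {\em label\/} $\tau_\be$ on each arc. We set
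\[
\la=a+b+\sum_{\be\in S}\be\,,\qquad
\eta=-\la+\sum_{\be\in S}\tau_\be\,\be\,,\qquad
s_S=\prod_{\be\in S}s_\be\,.
\]
\end{defn}

Notice that $\la$ is orthogonal to $S$. Let $\al\notin\pm S$ be a root, and let $n_\pm$ be the number of arcs $\be$ with $(\al,\be)=\pm1$. Adding any subset of the arcs to $a$ or $b$ gives a weight in the same $W$-orbit. It follows that
\begin{equation}\label{eqn:ineq}
n_--1\ \leq\ (a,\al),\ (b,\al)\ \leq\ 1-n_+
\quad\text{and}\quad
|(\la,\al)|\ \leq\ 2-n_+-n_-\,.
\end{equation}
In particular $n_++n_-\leq2$. The projection of $\al$ to the span of $S$ thus has length at most one, so $\al$ does not belong to this span.

A simple root $\al$ is called {\em real\/} for $\si$ if $\al\in S$. If $\al$ is orthogonal to both $S$ and $\la$, then it is {\em compact\/} when $(a,\al)=0$ and {\em non-compact\/} otherwise. All other simple roots are {\em complex}. Set
\[
\Inv(\si)=\{\de\in\Phi^+\ssm S\mid(\la,\de)<0\,,\text{ or }
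(\la,\de)=0\text{ and }s_S\de<0\}\,.
\]
The simple roots in $\Inv(\si)$ are complex and will be called {\em descents}. The remaining complex roots and the non-compact roots are called {\em ascents}.

If $\al$ is complex, then $s_\al\si$ denotes the state with pattern $(s_\al a,s_\al b,s_\al S)$, where each arc keeps its label. For a complex ascent we put $\al*\si=s_\al\si$. For a non-compact root, $\al*\si$ is obtained by subtracting $\al$ from whichever of $a$ and $b$ has inner product $1$ with $\al$, and adding $\al$ as a new arc with label $0$.

\begin{lemma}\label{lem:comb}
{\rm(a)} A complex root $\al$ is an ascent of $\si$ if and only if it is a descent of $s_\al\si$. In this case $\dim s_\al\si=\dim\si+1$.\smallskip

\noindent{\rm(b)} A state has no descents if and only if $\la$ is dominant and $S\subset\Delta$. Such a state has no gaps.
\end{lemma}

\begin{proof}
The first claim of (a) is clear if $(\la,\al)\neq0$. Otherwise it holds because $s_{s_\al S}\al=-s_\al s_S\al$ and $s_S\al\neq\pm\al$.

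A root $\de\notin S$ with $(a,\de)=(b,\de)=-1$ is a gap if and only if $\de>0$ and $\be-\de>0$ for all arcs $\be$ with $(\be,\de)=1$. Hence $s_\al$ matches gaps with gaps, except possibly when $\de$ or some $\be-\de$ equals $\pm\al$. After exchanging $\si$ and $s_\al\si$ if necessary, the unordered pair $(a,\al),(b,\al)$ is $\{-1,0\}$, $\{-1,-1\}$, or $\{0,0\}$. In the first two cases $\al$ is a descent by \eqref{eqn:ineq}. In the first case $\ell(a)+\ell(b)$ drops by one and the gaps correspond. In the second case it drops by two and the single gap $\al$ is lost.

In the third case we have $n_\pm\leq1$. The only gap that can be lost is $\be-\al$, for an arc $\be$ with $(\be,\al)=1$, and its image $\be$ is never a gap of $s_\al\si$. The root $\be-\al$ is a gap exactly when $n_-=0$, or when the arc $\be'$ with $(\be',\al)=-1$ satisfies $s_S\al=\be'-(\be-\al)>0$. So a gap is lost if and only if $\al$ is an ascent. By symmetry, a gap is gained if and only if $\al$ is a descent. This proves (a).

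If $\la$ is dominant and $S\subset\Delta$, then there are clearly no descents. Assume conversely that there are none. Then $\la$ is dominant. If $S'=S\ssm\Delta$ is not empty, then $s_{S'}$ is a non-trivial element of the stabilizer of $\la$, so $s_{S'}\al<0$ for some simple root $\al$ orthogonal to $\la$. We have $\al\notin S$ and $s_{S'}\al\notin-(S\cap\Delta)$. Therefore $s_S\al<0$ and $\al$ is a descent, a contradiction. Finally, any $\de\in\Phi(a,b)\ssm S$ satisfies $0\leq(\la,\de)=n_+-2$. It is therefore not orthogonal to some arc, and this simple root precedes $\de$.
\end{proof}

By repeatedly reflecting in the first descent, we can write any state as
\begin{equation}\label{eqn:word}
\si=s_{\al_m}\cdots s_{\al_2}s_{\al_1}\si_0\,,
\end{equation}
where $\si_0$ has no descents and each $\al_j$ is a complex ascent of the state it is applied to. We call $\si_0$ the {\em base\/} and $(\al_1,\dots,\al_m)$ the {\em word\/} of $\si$. The word depends only on the pattern.

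For $\al\in\Delta$ define a set of at most two states by
\[
R_\al(\si)=\begin{cases}
\{\al*\si\} & \text{if $\al$ is an ascent and $(\eta,\al)\neq0$,}\\
\{\al*\si,\ \si\} & \text{if $\al$ is an ascent and $(\eta,\al)=0$,}\\
\{\si\text{ with $\tau_\al$ negated}\} & \text{if $\al\in S$ and $\tau_\al>0$,}\\
\emptyset & \text{otherwise.}
\end{cases}
\]
In all of these states the vector $\eta$ has been replaced with $s_\al\eta$. We apply $R_\al$ to a multiset of states by applying it to each member.

\subsection{Moves}

A state is {\em regular\/} if the numbers $|\tau_\be|$ are distinct and different from $0$ and $1$. It is {\em standard\/} if its labels are larger than $1$ and strictly decrease along the order $\prec$. A standard state without gaps is called a {\em leaf}. Any other state $\si$ has {\em children}, given by the first of the following moves that applies.\smallskip

\noindent{\bf Perturb.} If $\si$ is not regular, subtract $i\vep$ from the label of the $i$-th arc, for each $i$. Here $\vep>0$ is so small that all strict inequalities among the numbers $0$, $\pm1$, $\pm\tau_\be$ are preserved. The result is the only child.\smallskip

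\noindent{\bf Turn.} If the label $\tau_\be$ of largest absolute value satisfies $\tau_\be<-1$, negate it. The result is the only child, and we speak of a {\em turn of $\be$}.\smallskip

\noindent{\bf Cross.} Assume that $\si$ is not standard. If its smallest label is less than $1$, let $\be$ be the arc with this label. Otherwise let $\be$ be the first arc for which the next smaller label belongs to an arc $\be'\prec\be$. Decrease $\tau_\be$ until the state ceases to be regular, and call the result $\ov\si$. Let $\ov\si_0$ and $(\al_1,\dots,\al_m)$ be its base and word, and put $\Sigma=\{\ov\si_0\}$. If $\ov\si_0$ has an arc with label $0$, include also in $\Sigma$ the two states obtained by deleting this arc and adding it to the first or to the second weight of $\ov\si_0$. The children of $\si$ are the members of $R_{\al_m}\cdots R_{\al_1}(\Sigma)$.\smallskip

\noindent{\bf Sweep.} If $\si$ is standard, let $\de$ be its last gap. Start with $\de$ and the arcs that precede it. Then go through the later roots of $\Phi(a,b)$ in increasing order, adding each root that is orthogonal to all roots chosen so far. Let $S^+$ be the resulting set, and let $\si^+$ be a standard state with pattern $(a,b,S^+)$. The only child $\si^-$ is obtained from $\si^+$ by changing the label of $\de$ to $\frac12$.\smallskip

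The moves depend on the labels only through the relative order of the numbers $0$, $\pm1$, $\pm\tau_\be$. No move creates the label $1$.

\begin{defn}
Consider a path from a state to a leaf in its tree of descendants. A turn on this path is {\em idle\/} if it occurs between a sweep and the next standard state, and the pattern is constant from the child of that sweep to this standard state. The {\em weight\/} of the leaf is
\[
\wt\ =\prod_{\text{idle turns}}(e^{-\be}-1)\ \prod_{\text{other turns}}e^{-\be}\,,
\]
where $\be$ is the arc being turned.
\end{defn}

\subsection{Littlewood-Richardson rule}

Call a non-negative integer combination $\ka$ of simple roots {\em admissible\/} if $\mu=\om+\om'-\ka$ is dominant.

\begin{lemma}\label{lem:adm}
If $\ka$ is admissible, then $\om-\ka\in W\om$ and $\om'-\ka\in W\om'$, and $\mu$ is orthogonal to every simple root in the support of $\ka$.
\end{lemma}

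\begin{proof}
Since $W\om$ consists of the shortest vectors in its coset, we have $2(\om,\ka)\leq(\ka,\ka)$, with equality only if $\om-\ka\in W\om$. The same holds for $\om'$. Adding these inequalities gives $(\mu,\ka)\leq0$. As $\mu$ is dominant, equality holds throughout.
\end{proof}

For admissible $\ka$, let $\si_\ka$ be the unique state with $a=\om-\ka$ and $b=\om'-\ka$ that has no gaps and has all labels equal to $-1$. Let $y\in W_Q$ be the shortest element with $y\mu=w_Q\mu$. We will see in Section~\ref{sec:init} that a reduced word for $y$ acts on $\si_\ka$ by complex ascents, so that $y\si_\ka$ is a state. Given $w\in W^Q$ and an effective degree $d$, fix a reduced expression $w=s_{\al_l}\cdots s_{\al_1}$. The {\em initial states\/} for $(w,d)$ are the members of the multisets
\[
R_{\al_l}\cdots R_{\al_1}(y\si_\ka)\,,
\]
for all admissible $\ka$ with $\ov\ka=d$. Let $\cT(w,d)$ be the forest formed by the initial states and their descendants.

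\begin{thm}\label{thm:main}
Let $Y=G/Q$ be a flag variety of simply laced type with minuscule quotients $G/P$ and $G/P'$. Let $u\in W^P$, $v\in W^{P'}$, $w\in W^Q$, and let $d\in H_2(Y;\Z)$ be effective. Then the forest $\cT(w,d)$ is finite, and the structure constant $N^{w,d}_{u,v}$ of $\QK_T(Y)$ is given by
\[
(-1)^{\ell(u)+\ell(v)+\ell(w)+\int_dc_1(T_Y)}\,N^{w,d}_{u,v}\ =\ \sum_\rho\wt(\rho)\,,
\]
where the sum is over the leaves $\rho$ of $\cT(w,d)$ with $(a,b)=(u\om,v\om')$.
\end{thm}

Each weight is a non-zero element of $\N[e^{-\al}-1:\al\in\Delta]$, so no cancellation occurs. The case $Q=P=P'$ gives the following.

\begin{cor}
If $X$ is a minuscule variety, then Theorem~\ref{thm:main} gives all Schubert structure constants of $\QK_T(X)$. Up to sign, the non-equivariant constant $N^{w,d}_{u,v}$ is the number of leaves of $\cT(w,d)$ with $(a,b)=(u\om,v\om)$ that are reached without idle turns.
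\end{cor}

In type A the weights $a$ and $b$ are sums of distinct characters $\vep_i$. We write a pattern as a string whose $i$-th letter is \pat{0}, \pat{+}, \pat{-}, or \pat{2}, according to whether $\vep_i$ occurs in neither weight, only in $a$, only in $b$, or in both. An arc $\vep_i-\vep_j$ joins a \pat{0} to a later \pat{2}, and we print these two letters as a pair of brackets. In the examples we let $\al_i=\vep_i-\vep_{i+1}$, ordered by their indices, and $\theta$ is the highest root.

\begin{example}
Let $Y=\SL(3)/B$, $\om=\vep_1$, and $\om'=\vep_1+\vep_2$. The admissible degrees are $0$ and $\theta$. For $d=0$ and the longest element $w_0$, the only initial state is \pat{0-2}. A sweep gives \pat{[-]}, which has base \pat{-[]} and word $(\al_1)$. In the following cross the label drops to $0$, and $\Sigma$ consists of \pat{-[]}, \pat{-+-}, and \pat{-{}-+}. Applying $R_{\al_1}$ gives the children
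\[
\pat{[-]}\,,\qquad\pat{-[]}\,,\qquad\pat{[]-}\,,\qquad\pat{-+-}\,.
\]
No further branching occurs, and the four leaves have weights $e^{-\theta}-1$, $e^{-\al_2}$, $e^{-\al_1}$, and $1$. Therefore
\[
N^{w_0,0}_{s_2s_1,s_1s_2}=1-e^{-\theta},\quad
N^{w_0,0}_{s_2s_1,s_2}=e^{-\al_2},\quad
N^{w_0,0}_{s_1,s_1s_2}=e^{-\al_1},\quad
N^{w_0,0}_{s_1,s_2}=-1\,.
\]
The state $\si_\theta$ is \pat{[-]} with label $-1$. Both simple roots are descents, so it contributes only for $w=1$. We obtain
\[
\cO^{s_2s_1}\star\cO^{s_1s_2}=(1-e^{-\theta})\,\cO^{w_0}+e^{-\theta}q_1q_2\,.
\]
\end{example}

\begin{example}
Let $Y=X=X'=\Gr(2,4)$, $w=1$, and $d=1$. Then $\ka=\al_2$, the state $\si_\ka$ is \pat{2[]0}, and the initial state is \pat{[20]}. After a turn of $\theta$ it is standard, with gaps $\al_1$ and $\al_3$. The first sweep leads to \pat{02+-}, \pat{02-+}, and \pat{02[]}. The second leads to nine leaves, each made of two blocks chosen from \pat{+-}, \pat{-+}, and \pat{[]}. Every block \pat{[]} comes from an idle turn. Indexing Schubert classes by partitions, the leaves \pat{+-{}-+} and \pat{[][]} give
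\[
N^{\emptyset,1}_{(2),(1,1)}=e^{-\theta}\quad\text{and}\quad
N^{\emptyset,1}_{(2,1),(2,1)}=e^{-\theta}(e^{-\al_1}-1)(e^{-\al_3}-1)\,.
\]
\end{example}

\section{Geometric proof of the moves}\label{sec:geom}

\subsection{Borel orbits}

Let $G$ act diagonally on $Z=X\times X'$, and choose root vectors $e_\al\in\operatorname{Lie}(G)$. For a state $\si$ with pattern $(a,b,S)$, set $e_S=\sum_{\be\in S}e_\be$ and
\[
z=z(a,b,S)=(a,\ \exp(e_S).b)\in Z\,,\qquad O(\si)=B.z\,.
\]
The orbit does not depend on the choice of root vectors. The point $z$ is fixed by the identity component $T_S$ of $\bigcap_{\be\in S}\ker\be$.

Each final segment $J$ of $(\Phi^+,\prec)$ defines a normal unipotent subgroup $U_J\subset B$. Set $H_J=\{(g,g')\in B\times B\mid g^{-1}g'\in U_J\}$.

\begin{lemma}\label{lem:dim}
The codimension of $H_J.z$ in $X_a\times X'_b$ is the number of gaps that do not belong to $J$. In particular, $\dim O(\si)=\dim\si$.
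\end{lemma}

\begin{proof}
Let $\fb_a,\fb_b\subset\fb$ be the stabilizers of $a$ and $b$, and set $g=\operatorname{Ad}\exp(e_S)$. The normal space to $H_J.z$ is $\fb/(\operatorname{Lie}U_J+\fb_a+g\fb_b)$. It suffices to show that $\fb_a+g\fb_b$ is spanned by $\ft$ and the vectors $e_\al$ for which $\al\in\Phi^+$ is not a gap.

The space $\ft+g\ft$ is spanned by $\ft$ and the $e_\be$ for $\be\in S$. For $\al>0$ we have $ge_\al=\sum_I\pm e_{\al+\sum_{\be\in I}\be}$, where $I$ runs over the sets of arcs $\be$ with $(\al,\be)=-1$. If $I\neq\emptyset$, then the corresponding root follows each $\be\in I$ and has inner product $1$ with it, so it is not a gap. Since no gap is a root of $\fb_a$ or $\fb_b$, this proves one inclusion.

Conversely, if $\al>0$ satisfies $(a,\al)=-1$ and $(b,\al)\geq0$, then $n_-=0$ by \eqref{eqn:ineq}, so $e_\al=ge_\al\in g\fb_b$. If $\de\in\Phi(a,b)$ is neither an arc nor a gap, then $\de=\be+\al$ for an arc $\be$ and a positive root $\al$ orthogonal to $a$ and $b$. This root has $n_-=1$, so $\pm e_\de=ge_\al-e_\al\in\fb_a+g\fb_b$.
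\end{proof}

\begin{lemma}\label{lem:parab}
Let $\al\in\Delta$, set $O=O(\si)$, and consider $m:P_\al\times^BO\to P_\al.z$.\smallskip

\noindent{\rm(a)} If $\al$ is an ascent, then $m$ is birational and $O(\al*\si)$ is dense in $P_\al.z$. In particular, $\dim(\al*\si)=\dim\si+1$.\smallskip

\noindent{\rm(b)} Otherwise $O$ is dense in $P_\al.z$. The map $[g,x]\mapsto(gB,g.x)$ identifies $m^{-1}(O)$ with the complement in $\bP^1\times O$ of the disjoint graphs of $j$ maps $\phi_i:O\to\bP^1\ssm\{0\}$, which are $B$-equivariant. Here $j$ is $0$, $1$, or $2$ when $\al$ is compact, a descent, or real, respectively.
\end{lemma}

\begin{proof}
Let $K$ be the stabilizer of $z$ in $P_\al$. The map $gB\mapsto Bg^{-1}.z$ gives a codimension-preserving bijection from the $K$-orbits in $\bP^1$ to the $B$-orbits in $P_\al.z$. The map $m$ is $P_\al$-equivariant, with fiber $K.0$ over $z$. It is therefore enough to determine the $K$-orbits.

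Assume that $\al\notin S$. Then $\al$ is not in the span of $S$, so $T_S\subset K$ is transitive on $\bP^1\ssm\{0,\infty\}$. The point $\infty$ corresponds to the pattern $(s_\al a,s_\al b,s_\al S)$. By Lemmas \ref{lem:comb}(a) and \ref{lem:dim}, the orbit $K.0$ is $\{0\}$ for a complex ascent and $\bP^1\ssm\{\infty\}$ for a descent.

If $\al$ is orthogonal to $S$, then the subgroup $\SL_2^\al$ of $\al$ commutes with $\exp(e_S)$. In the compact case it fixes $z$, so $K.0=\bP^1$. In the non-compact case it acts diagonally on a product of two lines through $z$. The points of the patterns of $\si$, of its reflection, and of $\al*\si$ all lie off the diagonal, and hence in $P_\al.z$. They belong to three different products of Schubert cells. So $K$ has two fixed points, and its dense orbit corresponds to $\al*\si$.

Finally, if $\al$ is real, then $\si$ has the pattern of $\al*\si'$ for a state $\si'$ in which $\al$ is non-compact. Hence $K.0$ is the complement of two fixed points.
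\end{proof}

\subsection{Polar divisors}

Let $V$ be an irreducible $T$-variety with an equivariant map to $Z$. By a {\em section\/} $\chi$ on $V$ we mean a formal product of rational powers of non-zero $T$-semi-invariant rational sections of $G$-equivariant line bundles pulled back from $Z$. A {\em model\/} of $(V,\chi)$ is a non-singular projective $T$-variety $M$ with a morphism $\pi:M\to Z$, equivariantly birational to $V$ over $Z$, on which $\dv\chi$ has simple normal crossings support. Let $\Pol\chi\subset M$ be the reduced sum of the components along which $\chi$ has negative order, and define
\[
[V,\chi]=[R\pi_*\cO_M(-\Pol\chi)]\in K^T(Z)\,.
\]

\begin{lemma}\label{lem:model}
The complex $R\pi_*\cO_M(-\Pol\chi)$ is independent of the model.
\end{lemma}

\begin{proof}
It is enough to compare $M$ with an equivariant log resolution $h:M'\to M$ of $E=\vep\dv\chi$. For small rational $\vep>0$ we have $-\Pol\chi=\lfloor E\rfloor$ on $M$ and $-\Pol\chi=\lfloor h^*E\rfloor$ on $M'$. By \cite[Lemma~9.2.19 and Thm.~9.4.1]{La} we have $Rh_*\cO(K_{M'}-\lfloor h^*E\rfloor)=\cO(K_M-\lfloor E\rfloor)$. Grothendieck duality now gives $Rh_*\cO(\lfloor h^*E\rfloor)=\cO(\lfloor E\rfloor)$.
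\end{proof}

Let $\chi$ be a $B$-semi-invariant section of weight $-\eta$ on a $B$-orbit $O\subset Z$, let $M$ be a $B$-equivariant model, and let $\al\in\Delta$. Write $u_\al(c)=\exp(ce_\al)$. The formula $\chi'([g,x])=g.\chi(x)$ for $g=u_\al(c)\dot s_\al$ defines a $B$-semi-invariant section of weight $-s_\al\eta$ on $P_\al\times^BM$. In $\SL_2$ we have $u_\al(c)\dot s_\al=u_{-\al}(c^{-1})\,\al^\vee(c)\,u_\al(-c^{-1})$, which shows that
\begin{equation}\label{eqn:div}
\dv\chi'=P_\al\times^B\dv\chi\ +\ (\eta,\al)\,F\,,
\end{equation}
where $F$ is the fiber over $0$. Thus $P_\al\times^BM$ is a model, and
\begin{equation}\label{eqn:induce}
[P_\al\times^BO,\chi']=\begin{cases}
D_\al[O,\chi]&\text{if $(\eta,\al)\geq0$,}\\
\ov D_\al[O,\chi]&\text{if $(\eta,\al)<0$.}\end{cases}
\end{equation}

\subsection{The class of a state}\label{sec:class}

For each state $\si$ we construct a $B$-equivariant resolution $M_\si$ of $\ov{O(\si)}$, together with $B$-semi-invariant functions $f_\be$ of weight $-\be$ on $O(\si)$ for $\be\in S$. These will depend only on the pattern. We then set
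\[
\chi_\si=(p_ap_b)^{-1}\prod_{\be\in S}f_\be^{\,\tau_\be-1},\qquad
[\si]=[O(\si),\chi_\si]\,,\qquad\sg\si=(-1)^{\dim\si}[\si]\,.
\]
The section $\chi_\si$ of $\cO_Z(-1,-1)$ has weight $-\eta$, and this determines it up to a scalar.

Assume first that $\si$ has no descents. By Lemmas \ref{lem:comb}(b) and \ref{lem:dim}, the arcs are simple and $O(\si)$ is dense in $X_a\times X'_b$. Choose reduced words for $a$ and $b$ whose leftmost letters are the commuting reflections $s_\be$, $\be\in S$. Then $\wh X_a\times\wh X'_b$ is a fiber bundle over $\prod_{\be\in S}(\bP^1\times\bP^1)$. Let $M_\si$ be its pullback to the product of the blow-ups of these surfaces at $(0,0)$. The factor of $\be$ gives an exceptional divisor $E_\be$, and three disjoint divisors $A_\be$, $C_\be$, $C'_\be$ coming from the diagonal and the two lines through $(0,0)$. Let $f_\be$ be the difference of the two affine coordinates on $(\bP^1\ssm\{0\})^2$. Then $\dv f_\be=A_\be-C_\be-C'_\be-E_\be$. The orders of $\chi_\si$ along $A_\be$, $C_\be$, $C'_\be$, $E_\be$ are therefore
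\[
\tau_\be-1\,,\qquad-\tau_\be\,,\qquad-\tau_\be\,,\qquad-\tau_\be-1\,.
\]
Its order is $-1$ along the remaining Bott-Samelson divisors. All these divisors have simple normal crossings.

\begin{lemma}\label{lem:base}
Let $\si$ have no descents, and let $\be\in S$.\smallskip

\noindent{\rm(a)} If $\tau_\be\leq0$, then the class $[\si]$ is unchanged when $E_\be$ is included in or excluded from $\Pol\chi_\si$.\smallskip

\noindent{\rm(b)} If $\tau_\be=0$, then adding $C_\be+C'_\be$ to $\Pol\chi_\si$ changes $[\si]$ to $[\si]-[\si']-[\si'']$. Here $\si'$ and $\si''$ are obtained by deleting the arc $\be$ and adding it to $a$ or to $b$.
\end{lemma}

\begin{proof}
In (a) the map to $Z$ contracts the rulings of $E_\be$. The rest of the polar divisor meets each ruling once, in $A_\be$, so the difference of the two classes is zero. In (b) the state $\si'$ has no descents by Lemma~\ref{lem:comb}(b). One of $C_\be$ and $C'_\be$ is its resolution, and $\Pol\chi_\si$ restricts to $\Pol\chi_{\si'}$, since $E_\be$ is polar. The other divisor plays the same role for $\si''$, and the two are disjoint.
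\end{proof}

For an arbitrary state \eqref{eqn:word} we set $M_\si=P_{\al_m}\times^B\cdots\times^BP_{\al_1}\times^BM_{\si_0}$. This is a resolution by Lemma~\ref{lem:parab}(a). The construction $\chi\mapsto\chi'$ provides the functions $f_\be$ and takes $\chi_{\si_0}$ to $\chi_\si$. So $M_\si$ is a model for every choice of labels.

\begin{lemma}\label{lem:forms}
As a function of the labels, the order of $\chi_\si$ along each boundary divisor of $M_\si$ is one of
\begin{equation}\label{eqn:forms}
-1,\ \ -2,\ \ -1\pm\tau_\be,\ \ -\tau_\be,\ \ -\tau_\be-\tau_{\be'},\ \
\tau_{\be'}-\tau_\be\qquad(\be'\prec\be)\,.
\end{equation}
In particular, $[\si]$ depends only on the pattern and on which of these numbers are negative.
\end{lemma}

\begin{proof}
The divisors coming from $M_{\si_0}$ were treated above. By \eqref{eqn:div}, the letter $\al_j$ gives a divisor $F_j$ with order $-(\eta,\de)$, where $\de=s_{\al_m}\cdots s_{\al_{j+1}}\al_j$.

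If $\al$ is a complex ascent of a state $\si'$, then $s_\al\Inv(\si')\subset\Inv(s_\al\si')$. Indeed, $\al\notin\Inv(\si')$, and the elements of $\Inv(\si')$ orthogonal to $\la$ are permuted by $-s_S$. Since $\al_j$ is a descent of $s_{\al_j}\cdots s_{\al_1}\si_0$, we obtain $\de\in\Inv(\si)$.

We have $-(\eta,\de)=(\la,\de)-\sum\tau_\be(\be,\de)$. If $(\la,\de)<0$, then \eqref{eqn:ineq} shows that this is $-1$, $-2$, or $-1\pm\tau_\be$. If $(\la,\de)=0$, then $\de-s_S\de=\sum(\be,\de)\be$ has positive height and at most two terms. This gives the last three possibilities.
\end{proof}

For a standard state the negative numbers in \eqref{eqn:forms} are the same as when all labels equal $1$. Hence $[\si]=[O(\si),(p_ap_b)^{-1}]$. For a leaf, Lemma~\ref{lem:dim} and \eqref{eqn:bs} then give
\begin{equation}\label{eqn:leaf}
\sg\si=(-1)^{\ell(a)+\ell(b)}\,\cI_a\boxtimes\cI_b\,.
\end{equation}

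\begin{prop}\label{prop:R}
Let $\si$ be a state, let $\al\in\Delta$, and set $k=(\eta,\al)$. Then
\[
\sum_{\si'\in R_\al(\si)}\sg{\si'}\ =\ \begin{cases}
-D_\al\sg\si&\text{if $k>0$,}\\
-\ov D_\al\sg\si&\text{if $k\leq0$.}\end{cases}
\]
\end{prop}

\begin{proof}
Let $\Theta$ be the class \eqref{eqn:induce} for $\chi=\chi_\si$. If $\al$ is an ascent, then $\Theta=[\al*\si]$ by Lemma~\ref{lem:parab}(a). This proves the claim, since for $k=0$ we have $\ov D_\al[\si]=\Theta-[\si]$.

Otherwise use Lemma~\ref{lem:parab}(b), and let $c$ be the affine coordinate on $\bP^1\ssm\{0\}$. The section $\chi'$ has no zeros or poles on $\bP^1\times O$ away from $F$ and the graphs. Comparing weights, we obtain $\chi'=\chi_\si\prod_i(c-\phi_i)^{k_i}$ up to a scalar, with $\sum k_i=-k$.

If $\al$ is compact, then $k=0$ and $\Theta=[\si]$. If $\al$ is a descent, then $x=c-\phi_1$ is a semi-invariant coordinate and $\chi'=x^{-k}\chi_\si$. On the model $\bP^1\times M_\si$ with this coordinate we find $\Theta=[\si]$ for $k=0$. For $k\neq0$ we find $\Theta=0$, because $\cO_{\bP^1}(-1)$ has no cohomology. In all these cases both sides of the identity vanish.

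Finally let $\al$ be real and set $\tau=\tau_\al$, so that $k=2\tau$. The closure of $\SL_2^\al.z$ is a product of two lines. On it $\chi_\si$ is a multiple of
\[
\det(v_1,v_2)^{\tau-1}\det(v_0,v_1)^{-\tau}\det(v_0,v_2)^{-\tau}\,,
\]
where $v_0$ spans the $B$-stable line in $\C^2$. Hence $k_1=k_2=-\tau$. The coordinate $x=(c-\phi_1)/(\phi_2-\phi_1)$ is $B$-invariant, and $\phi_2-\phi_1$ is a multiple of $f_\al$. So $\chi'=(x(x-1))^{-\tau}\chi_{\si'}$, where $\si'$ is $\si$ with $\tau_\al$ negated. The first factor has two poles if $\tau>0$, none if $\tau=0$, and one if $\tau<0$. Accordingly $\Theta$ equals $-[\si']$, $[\si]$, or $0$, as required.
\end{proof}

\subsection{The four moves}

\begin{prop}\label{prop:moves}
Let $\si$ be a non-standard state with no label equal to $1$. If its move is a turn of $\be$ with child $\si'$, then $\sg\si=e^{-\be}\sg{\si'}$. Otherwise $\sg\si$ is the sum of $\sg{\si'}$ over all children $\si'$.

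If the move is a cross that decreases $\tau_\be$, then one child is $\ov\si$. Every other child has smaller dimension, and its orbit lies in the image of a divisor of $M_\si$ along which $f_\be$ has a pole.
\end{prop}

\begin{proof}
Since no label is $1$, a perturbation makes every vanishing number in \eqref{eqn:forms} positive. So the class is unchanged.

In a turn, each order that involves $\tau_\be$ has the sign of its $\tau_\be$-term. The coefficient $\pm1$ of this term is the order of $f_\be$. Therefore $\Pol\chi_\si=\Pol\chi_{\si'}+\dv f_\be$ on $M_\si$. Since $f_\be$ has weight $-\be$, we get $[\si]=e^{-\be}[\si']$.

In a cross, the label $\tau_\be$ stops at $0$, at $-1$, at some $-\tau_{\be'}$, or at $\tau_{\be'}$ with $\be'\prec\be$. So exactly one of the numbers \eqref{eqn:forms} vanishes for $\ov\si$. It contains $\tau_\be$ with coefficient $-1$ and is negative for $\si$, while the others keep their signs. Lemma~\ref{lem:base} shows that the base $\si_0$ of $\si$ satisfies $\sg{\si_0}=\sum_{\si'\in\Sigma}\sg{\si'}$. By \eqref{eqn:induce}, $\sg\si$ is obtained from $\sg{\si_0}$ by applying one operator for each $j$. This operator is $-D_{\al_j}$ if $\chi_{\ov\si}$ has positive order along $F_j$, and $-\ov D_{\al_j}$ otherwise. All members of $\Sigma$ have the same vector $\eta$, and $R_\al$ replaces it with $s_\al\eta$. The operators are therefore those of Proposition~\ref{prop:R} at every step, which proves the identity.

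The child $\ov\si$ arises by starting from $\ov\si_0$ and passing to $\al_j*\si'$ at each step. Any other child either starts from another member of $\Sigma$, or first deviates by keeping the current state at a step $j$ with $(\eta,\al_j)=0$. Its dimension is therefore smaller. Since all orbits in $R_\al(\si')$ lie in $P_\al.O(\si')$, its orbit lies in the image of one of the divisors from Lemma~\ref{lem:base}(b), or in the image of $F_j$. The order along that divisor is the vanishing number, so $f_\be$ has a pole there.
\end{proof}

Now let $\si$ be standard with last gap $\de$. Let $H\subset H^+$ be the groups $H_J$ for $J=\{\be\succ\de\}$ and $J=\{\be\succeq\de\}$. Let $S_0$ be the set of arcs preceding $\de$, and put $z_0=z(a,b,S_0)$, $\Omega=H.z_0$, and $\Omega^+=H^+.z_0$. Then $O(\si)\subset\Omega$ and $O(\si^+)\subset\Omega^+$. By Lemma~\ref{lem:dim} both inclusions are dense, and $\dim\Omega^+=\dim\Omega+1$.

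\begin{prop}\label{prop:sweep}
We have $\sg\si=\sg{\si^-}-\sg{\si^+}$. The function $f_\de$ on $O(\si^+)$ extends to a regular function on $\Omega^+$.
\end{prop}

\begin{proof}
The map $c\mapsto(1,u_\de(c))H$ identifies $\bA^1$ with $H^+/H$, and the diagonal subgroup $B$ acts on this line by the character $\de$. The stabilizers of $z_0$ in $H$ and $H^+$ have the same dimension. So the orbit of the origin under the latter stabilizer is finite. It is also stable under $T_{S_0}$, which acts non-trivially, so it is a single point. The two stabilizers are therefore equal. It follows that $(c,x)\mapsto(1,u_\de(c)).x$ is an isomorphism $\bA^1\times\Omega\to\Omega^+$. The coordinate $c$ is $B$-semi-invariant of weight $-\de$, so we may take $f_\de=c$.

Set $\chi=(p_ap_b)^{-1}$. Its pullback to $\bA^1\times M_\si$ is independent of $c$. By $T$-equivariant blow-ups of $\bP^1\times M_\si$ over $c=\infty$, we obtain a model $M$ for all the sections $\chi c^{-\vep}$ on $O(\si^+)$. Lemma~\ref{lem:forms} gives $[\si^+]=[O(\si^+),\chi]$ and $[\si^-]=[O(\si^+),\chi c^{-\vep}]$ for $0<\vep<1$. For small $\vep$ we have $\Pol(\chi c^{-\vep})=\Pol\chi+\{c=0\}$ on $M$. The divisor $\{c=0\}$ is $M_\si$, so the restriction sequence gives $[\si^+]-[\si^-]=[\si]$.
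\end{proof}

\begin{thm}\label{thm:expand}
Let $\si$ be a state with no label equal to $1$. Then its tree of descendants is finite, and
\[
\sg\si\ =\ \sum_\rho\ \wt(\rho)\,(-1)^{\ell(a)+\ell(b)}\,\cI_a\boxtimes\cI_b\,,
\]
where the sum is over the leaves $\rho$, and $a,b$ are the weights of the pattern of $\rho$.
\end{thm}

\begin{proof}
A non-standard state has exactly one child with the same pattern, and all other children have smaller dimension. Follow the children with the same pattern. As long as some label is less than $1$, the smallest label passes finitely many of the values $0$, $-1$, $-\tau_{\be'}$ and is then turned, which makes it larger than $1$. After that, each cross and perturbation corrects the order of one pair of labels. So every branch reaches a standard state in finitely many steps.

Now let $\si$ be standard with last gap $\de$. On the branch from $\si^-$ with constant pattern, only the arc $\de$ is crossed or turned. It is turned exactly once, and the branch ends in a standard state with class $\sg{\si^+}$. Together with the term $-\sg{\si^+}$ of Proposition~\ref{prop:sweep}, this branch contributes $(e^{-\de}-1)\sg{\si^+}$. This is the weight of an idle turn. The formula therefore follows from Propositions \ref{prop:moves} and \ref{prop:sweep} and \eqref{eqn:leaf}, once we show that each branch contains only finitely many sweeps.

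Order patterns first by $\ell(a)+\ell(b)$, and then by the dictionary order on their increasing lists of gaps. We claim that the next standard state $\si'$ on any branch from $\si$ is smaller than $\si$. The list of $\si^+$ is a proper prefix of that of $\si$. On any other branch, Propositions \ref{prop:moves} and \ref{prop:sweep} show that $O(\si')\subset\ov{\Omega^+}\ssm\Omega^+$. Either $\ell(a)+\ell(b)$ has decreased, or $\si'$ has the same weights $a,b$ as $\si$.

In the latter case, apply Lemma~\ref{lem:dim} to the groups $H_J\supset H^+$. For each root $\be\preceq\de$, it shows that $\si'$ has at least as many gaps before $\be$ as $\si$ has, and strictly more when $\be=\de$. So the first root at which the two sets of gaps differ precedes $\de$ and is a gap of $\si'$. This proves the claim, and there are only finitely many patterns.
\end{proof}

\section{Quantum terms}\label{sec:init}

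\subsection{Complete flag varieties}

For each effective degree $d$ of $Y$, define a $\Gamma$-linear map $F^Y_d:K^T(Y)\to K^T(Z)$ by
\[
F^Y_d(\cI_w)=\sum_{u\in W^P,\ v\in W^{P'}}N^{w,d}_{u,v}\ \cI_{u\om}\boxtimes\cI_{v\om'}\,.
\]
Let $h:\ov{\mathcal M}_{0,3}(Y,d)\to Z$ be given by the first two evaluation maps followed by the projections to $X$ and $X'$. Let $\psi_d=(\ev_1)_*\ev_2^*$ be defined using $\ov{\mathcal M}_{0,2}(Y,d)$. Then \eqref{eqn:N} says that
\begin{equation}\label{eqn:F}
F^Y_d\ =\ h_*\ev_3^*\ -\sum_{0<d'\leq d}F^Y_{d-d'}\,\psi_{d'}\,.
\end{equation}
All maps here are $G$-equivariant, so $F^Y_d$ commutes with the Demazure operators.

Let $\ka\neq0$ be admissible, and set $a=\om-\ka$, $b=\om'-\ka$, and $\mu=\om+\om'-\ka$. Let $L$ be the Levi subgroup given by the support of $\ka$. By Lemma~\ref{lem:adm}, this is also the support of reduced words for $a$ and for $b$. It is therefore connected and contains the simple roots of $\om$ and $\om'$. The weights $a=\mu-\om'$ and $b=\mu-\om$ are antidominant for $L$. So $X_a$ and $X'_b$ are minuscule varieties for the simple group $[L,L]$, and $\mu$ restricts to the zero weight of this group.

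\begin{prop}\label{prop:const}
We have $F^{G/B}_\ka(\cO_1)=e^{-\ka}\,\cI_{\om-\ka}\boxtimes\cI_{\om'-\ka}$ if $\ka$ is admissible, and $F^{G/B}_\ka(\cO_1)=0$ otherwise.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:kato}(b), the constant $N^{1,\ka}_{u,v}$ vanishes unless $\mu$ is dominant, in which case it is the coefficient of $\xi_\mu$ in $\xi_{u\om}\,\xi_{v\om'}$. The case $\ka=0$ is clear, so let $\ka\neq0$ be admissible. Curves of degree at most $\ka$ lie in the fibers of $G/B\to G/LB$, and their moduli spaces are fiber bundles over $G/LB$. By \eqref{eqn:F}, the class $F^{G/B}_\ka(\cO_1)$ is the pushforward from $X_a\times X'_b$ of the corresponding class for $LB/B$. Since $T$ acts on $LB/B$ through the adjoint group of $L$, we may replace $G$ with $[L,L]$ and assume that $\mu=0$.

The class dual to $\xi_0$ is the ideal sheaf of the opposite Schubert divisor of the affine Grassmannian. This line bundle has weight $\nu$ at $t^\nu$ \cite{KK}. Hence the coefficient of $\xi_0$ in a class on the neutral component is its image under the ring homomorphism $[t^\nu]\mapsto e^\nu$. This homomorphism sends $\xi_{u\om}$ to the Euler characteristic of $\cO_X(-1)$ on $X^u$. Up to a character, $\cO_X(-1)$ is the ideal sheaf of $\partial X_a$ in $X_a=X$. So the Euler characteristic vanishes unless $u\om=a$, in which case $X^u$ is a point and it equals $e^a$. The same applies to $v$, and $a+b=-\ka$.
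\end{proof}

\begin{prop}\label{prop:start}
For admissible $\ka$, the state $\si_\ka$ satisfies $\la=\mu$, $\eta=-\om-\om'$, and $[\si_\ka]=F^{G/B}_\ka(\cO_1)$.
\end{prop}

\begin{proof}
We may assume that $\ka\neq0$. Since $b=\mu-\om$, the representations of $L$ with highest weights $\om$ and $\om'$ are dual up to the character $\mu$. Their pairing is an $LB$-semi-invariant section $p$ of $\cO(1,1)$ on $X_a\times X'_b$, of weight $-\mu$. The orbit $O(\si_\ka)$ is dense in this variety, so $p$ does not vanish at $z(a,b,S)$. This point is conjugate under $\prod_{\be\in S}\SL_2^\be\subset L$ to the fixed point $(a+\sum\be,\,b)$. Comparing weights there gives $\la=\mu$. Hence $\sum\be=\ka$ and $\eta=-\mu-\ka=-\om-\om'$.

It follows that $p^{-1}=\chi_{\si'}$, where $\si'$ is obtained from $\si_\ka$ by changing all labels to $0$. Since $\la$ is dominant, all roots in $\Inv(\si_\ka)$ are orthogonal to $\la$. So the orders along the divisors $F_j$ are among the last three numbers in \eqref{eqn:forms}, and they are non-negative for both states. The two polar divisors therefore differ only by the divisors $E_\be$, and $[\si_\ka]=[\si']$ by Lemma~\ref{lem:base}(a).

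The projection $X_a\times X'_b\to X_a$ is an $L$-homogeneous bundle. On the fiber over $\om$, the section $p$ restricts to $p_b$. Choose a model of this fiber that is equivariant for $L\cap P$, and induce it to $L$. Lemma~\ref{lem:model} and \eqref{eqn:bs} then show that $[\si']$ is the class of the ideal sheaf of $\{p=0\}$ in $X_a\times X'_b$. Therefore
\[
[\si']=e^{-\mu}\,[\cO_{X_a\times X'_b}(-1,-1)]=e^{a+b-\mu}\,\cI_a\boxtimes\cI_b\,.
\]
Since $a+b-\mu=-\ka$, the result follows from Proposition~\ref{prop:const}.
\end{proof}

\subsection{Arbitrary flag varieties}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On $G/B$ we have $\sum_{x\in W_Q}\cI_x=\cO_{w_Q}=D_{w_Q}\cO_1$. Theorem~\ref{thm:kato}(a) and Propositions \ref{prop:const} and \ref{prop:start} therefore give
\[
F^Y_d(\cI_w)\ =\ \ov D_w\,F^Y_d(\cO_1)\ =\ \sum_\ka\ov D_wD_{w_Q}[\si_\ka]\,,
\]
where the sum is over all admissible $\ka$ with $\ov\ka=d$.

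Fix $\ka$. The vector $\eta=-\om-\om'$ is invariant under $W_Q$. When $(\eta,\al)=0$, Proposition~\ref{prop:R} says that $D_\al[\si]$ equals $[\al*\si]$ for an ascent and $[\si]$ otherwise. Write $w_Q=yx$ as a reduced product, where $x\in W_Q$ fixes $\mu$. For $\al\in\Phi_Q^+$ we have
\begin{equation}\label{eqn:01}
(\mu,\al)=-(\ka,\al)=(a,\al)=(b,\al)\in\{0,1\}\,.
\end{equation}
For each letter $\al$ of $x$, the variety $X_a\times X'_b$ is thus $P_\al$-stable, so $\al$ is not an ascent of $\si_\ka$. Each letter of $y$ is a complex ascent when it is applied, because it has positive inner product with the current weight $\la$. Hence $D_{w_Q}[\si_\ka]=[y\si_\ka]$.

By \eqref{eqn:01} we have $\ell(y)=-\sum_{\al\in\Phi_Q^+}(\ka,\al)$. Since $\ell(a)$ and $\ell(b)$ both equal the height of $\ka$, we also have $\ell(a)+\ell(b)=\sum_{\al\in\Phi^+}(\ka,\al)$. It follows that
\[
\dim y\si_\ka=\sum_{\al\in\Phi^+\ssm\Phi_Q^+}(\ka,\al)=\int_dc_1(T_Y)\,.
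\]

Finally, $-\om-\om'$ is antidominant and the expression for $w$ is reduced. So we have $k\leq0$ at every step when Proposition~\ref{prop:R} is applied along this expression. We obtain
\[
(-1)^{\ell(w)+\int_dc_1(T_Y)}\,F^Y_d(\cI_w)\ =\ \sum_\si\sg\si\,,
\]
where the sum is over the initial states for $(w,d)$. All their labels are $-1$ or $0$. The theorem now follows from Theorem~\ref{thm:expand} by comparing the coefficients of $\cI_{u\om}\boxtimes\cI_{v\om'}$.
\end{proof}

\begin{thebibliography}{BCMP26}

\bibitem[AP]{AP} P.~Achinger and N.~Perrin, \emph{Spherical multiple flags}, Adv. Stud. Pure Math. \textbf{71} (2016).

\bibitem[Br]{Br} M.~Brion, \emph{Positivity in the Grothendieck group of complex flag varieties}, J. Algebra \textbf{258} (2002).

\bibitem[Bu]{Bu} A.~S. Buch, \emph{Mutations of puzzles and equivariant cohomology of two-step flag varieties}, Ann. of Math. \textbf{182} (2015).

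\bibitem[BCMP18]{BCMP18} A.~S. Buch, P.-E. Chaput, L.~C. Mihalcea, and N.~Perrin, \emph{A Chevalley formula for the equivariant quantum $K$-theory of cominuscule varieties}, Algebr. Geom. \textbf{5} (2018), arXiv:1604.07500.

\bibitem[BCMP22]{BCMP22} A.~S. Buch, P.-E. Chaput, L.~C. Mihalcea, and N.~Perrin, \emph{Positivity of minuscule quantum $K$-theory}, arXiv:2205.08630.

\bibitem[BCMP26]{BCMP26} A.~S. Buch, P.-E. Chaput, L.~C. Mihalcea, and N.~Perrin, \emph{Positivity in equivariant quantum $K$-theory of $G/P$}, arXiv:2612.35179.

\bibitem[BCP]{BCP} A.~S. Buch, P.-E. Chaput, and N.~Perrin, \emph{Seidel and Pieri products in cominuscule quantum $K$-theory}, arXiv:2308.05307.

\bibitem[BM]{BM} A.~S. Buch and L.~C. Mihalcea, \emph{Quantum $K$-theory of Grassmannians}, Duke Math. J. \textbf{156} (2011).

\bibitem[BS]{BS} A.~S. Buch and M.~J. Samuel, \emph{$K$-theory of minuscule varieties}, J. Reine Angew. Math. \textbf{719} (2016).

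\bibitem[CL]{CL} C.~H. Chow and N.~C. Leung, \emph{Quantum $K$-theory of $G/P$ and $K$-homology of affine Grassmannian}, arXiv:2201.12951.

\bibitem[FGLX]{FGLX} N.~J.~Y. Fan, P.~L. Guo, C.~Li, and R.~Xiong, \emph{Schubert calculus in the eye of the storm}, arXiv:2611.25956.

\bibitem[GM]{GM} J.~Gandini and A.~Maffei, \emph{The Bruhat order on Hermitian symmetric varieties and on abelian nilradicals}, arXiv:1708.05523.

\bibitem[Gi]{Gi} A.~Givental, \emph{On the WDVV equation in quantum $K$-theory}, Michigan Math. J. \textbf{48} (2000).

\bibitem[GKM]{GKM} V.~Gorbounov, C.~Korff, and L.~C. Mihalcea, \emph{Quantum $K$-structure constants and cylindric Grothendieck polynomials for Grassmannians}, arXiv:2610.31607.

\bibitem[Ha]{Ha} J.~Hamlin, \emph{Hook multiplication in the quantum $K$-theory of Grassmannians}, arXiv:2601.08038.

\bibitem[Hi]{Hi} A.~Hirschowitz, \emph{Le groupe de Chow \'equivariant}, C. R. Acad. Sci. Paris \textbf{298} (1984).

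\bibitem[Ka1]{Ka1} S.~Kato, \emph{Loop structure on equivariant $K$-theory of semi-infinite flag manifolds}, arXiv:1805.01718.

\bibitem[Ka2]{Ka2} S.~Kato, \emph{On quantum $K$-groups of partial flag manifolds}, arXiv:1906.09343.

\bibitem[Kn]{Kn} A.~Knutson, \emph{Schubert calculus and shifting of interval positroid varieties}, arXiv:1408.1261.

\bibitem[KZ]{KZ} A.~Knutson and P.~Zinn-Justin, \emph{Schubert puzzles and integrability I: invariant trilinear forms}, arXiv:1706.10019.

\bibitem[KW]{KW} J.~Koncki and A.~Weber, \emph{Hecke algebra action on twisted motivic Chern classes and $K$-theoretic stable envelopes}, arXiv:2301.12746.

\bibitem[KK]{KK} B.~Kostant and S.~Kumar, \emph{$T$-equivariant $K$-theory of generalized flag varieties}, J. Differential Geom. \textbf{32} (1990).

\bibitem[KLNS]{KLNS} T.~Kouno, C.~Lenart, S.~Naito, and D.~Sagaki, \emph{Quantum $K$-theory Chevalley formulas in the parabolic case}, arXiv:2109.11596.

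\bibitem[LLMS]{LLMS} T.~Lam, C.~Li, L.~C. Mihalcea, and M.~Shimozono, \emph{A conjectural Peterson isomorphism in $K$-theory}, J. Algebra \textbf{513} (2018).

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LNS]{LNS} C.~Lenart, S.~Naito, and D.~Sagaki, \emph{A general Chevalley formula for semi-infinite flag manifolds and quantum $K$-theory}, arXiv:2010.06143.

\bibitem[Li]{Li} P.~Littelmann, \emph{On spherical double cones}, J. Algebra \textbf{166} (1994).

\bibitem[NNS]{NNS} S.~Naito, D.-K. Nguyen, and D.~Sagaki, \emph{Pieri formula for the torus-equivariant quantum $K$-theory of flag manifolds of type $A$}, arXiv:2611.29505.

\bibitem[PY]{PY} O.~Pechenik and A.~Yong, \emph{Equivariant $K$-theory of Grassmannians}, Forum Math. Pi \textbf{5} (2017).

\bibitem[RS]{RS} R.~W. Richardson and T.~A. Springer, \emph{The Bruhat order on symmetric varieties}, Geom. Dedicata \textbf{35} (1990).

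\bibitem[TY]{TY} H.~Thomas and A.~Yong, \emph{A combinatorial rule for (co)minuscule Schubert calculus}, Adv. Math. \textbf{222} (2009).

\bibitem[Va]{Va} R.~Vakil, \emph{A geometric Littlewood-Richardson rule}, Ann. of Math. \textbf{164} (2006).

\bibitem[Wy]{Wy} B.~J. Wyser, \emph{$GL(p)\times GL(q)$-orbit closures on the flag variety and Schubert structure constants for $(p,q)$-pairs}, arXiv:1109.0336.

\end{thebibliography}

\end{document}
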